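\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\scalar}[2]{\langle #1, #2\rangle}
\DeclareMathOperator{\vertices}{vert}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\ex}{ex}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}{Remark}

\title{Certifying the Vertex Set of a Polytope in Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Enumerating the vertices of a polytope given by $n$ inequalities in $\R^d$ comes down to deciding whether a list of $m$ points already contains all of them. Allamigeon, Id-Sahra and Strub recently gave certificates for this property. These are built from a triangulation of the normal fan, and they can have size $n^{\Omega(d)}$ even when $n$ and $m$ are polynomial in $d$.

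We present a completeness criterion that consists of $O\big(d\,m^2\,n^{\sqrt{8d\ln m}}\big)$ local tests on the incidence matrix between points and inequalities. It makes no assumption on degeneracy and needs no auxiliary certificate. The tests are performed near chains of faces, each of which is selected by a small subset of the list.

It follows that the $m$ vertices of any rational polytope can be enumerated deterministically in time $n^{O(\sqrt{d\log m})}$, up to a factor polynomial in the input size. To our knowledge, this is the first general bound that is subexponential in the dimension when the input and the output have polynomial size. Whether polynomial certificates exist remains open.
\end{abstract}

\section{Introduction}\label{sec:introduction}

A polytope can be described by linear inequalities or by its vertices, and computing the second description from the first is the \emph{vertex enumeration problem}. The output may be exponentially larger than the input, so the cost is measured in terms of three parameters: the dimension $d$, the number $n$ of inequalities and the number $m$ of vertices. The difficulty lies in knowing when to stop. Indeed, enumeration reduces in polynomial time to the \emph{completeness problem}, also called polytope verification: given a list of points of the polytope, decide whether it contains every vertex~\cite{ABS97}. The question of its complexity goes back to Lov\'asz (see~\cite{Seymour94}). The problem is in $\coNP$, and it is not known to be in $\NP$~\cite{KP03}.

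Enumeration takes time polynomial in the input and output for simple polytopes~\cite{AF92}, simplicial polytopes~\cite{BFM98} and $0/1$-polytopes~\cite{BL98}. For every fixed $d \geq 4$, it takes time $O(n^{\lfloor d/2\rfloor})$~\cite{Chazelle93}. The general methods, however, build an auxiliary object: a sequence of intermediate polyhedra, a triangulation, or the whole face lattice. Each of these can be superpolynomially larger than the input and the output together~\cite{ABS97,Bremner99}. The same obstacle limits the certification method of Allamigeon, Id-Sahra and Strub~\cite{AIS26}. Their certificate contains a family $F$ of $d$-subsets of inequalities, in practice a triangulation of the normal fan, and it is checked in time $O(\poly(d,n)(m+\#F))$. This is very efficient on their benchmarks, but it gives no useful bound in terms of $d$, $n$ and $m$ alone.

\paragraph{Contribution}
We show that the completeness of a list of $m$ points can be decided in time
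\[
O\Big(d^2\, m^3\, n^{3+\sqrt{8d\ln m}}\Big)
\]
and polynomial space (Theorem~\ref{th:completeness}). The only numerical step is to evaluate the inequalities at the points. Everything else is done on the resulting incidence matrix, and no certificate has to be supplied. The exponent is $o(d)$ whenever $\log m=o(d)$. In particular, when $n$ and $m$ are polynomial in $d$, the running time is $2^{O(\sqrt d\,\log^{3/2} d)}$. We are not aware of an earlier $2^{o(d)}$ bound in this regime, even for nondeterministic algorithms.

The result rests on a \emph{guided-descent criterion} (Theorem~\ref{th:criterion}). An incomplete list always causes a local defect somewhere in the lattice generated by the incidences. This lattice may have $n^{\Omega(d)}$ elements. We prove that some defect lies fewer than $k$ steps below a chain that can be reconstructed from about $2(d/k)\ln n$ points of the list, and we balance the two quantities.

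We then derive three further results. If each inequality is active at no more than $d+\Delta$ points, completeness can be decided in time $m\,n^{O(1+\sqrt\Delta)}$ (Theorem~\ref{th:degeneracy}). Together with its polar version, this recovers the polynomial cases of simple and simplicial polytopes. Next, the vertices of any rational polytope can be enumerated in time $n^{O(\sqrt{d\log m})}$, up to a factor polynomial in the input size (Theorem~\ref{th:enumeration}). Finally, there are polytopes with $n=m=O(d^2)$ for which every certificate in the format of~\cite{AIS26} has size $n^{\Omega(d)}$, and the same holds for their polars (Proposition~\ref{prop:lower}). Our bound is $n^{O(\sqrt{d\log d})}$ on these polytopes.

These are worst-case results with pen-and-paper proofs. We have neither implemented nor formalized them, and they do not settle membership in $\NP$.

\paragraph{Related Work}
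Our starting point is~\cite{AIS26}, whose aim of replacing numerical computations by combinatorial tests we share. The other close predecessor is the work of Joswig and Ziegler~\cite{JZ04}. They show that completeness depends only on $d$ and on the incidence matrix, and they decide it by a homology computation. Their algorithm is polynomial for constant $\Delta$, with boundary matrices whose size grows like $\binom{d+\Delta}{d}$. They also certify \emph{in}completeness by a ridge that lies in a single facet of a pulling complex. Our local test looks for the same kind of defect, namely a failure of the diamond property. That property is also used by Dobbins~\cite{Dobbins} to characterize incidence relations of polytopes. The test itself is therefore not new. Our contribution is to show that it need only be run at few places.

Output-sensitive algorithms such as~\cite{FLM97} enumerate all faces, and the face lattice can be generated from the incidences~\cite{KP02}. Their cost is at least the number of faces, which is $n^{\Omega(d)}$ for the polytopes of Section~\ref{sec:comparison}. For unbounded polyhedra, deciding whether a list of vertices can be extended is $\NP$-hard when the extreme rays are left out of the list~\cite{KBBEG08}. That result does not apply to polytopes.

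Two general ideas are borrowed. Searching along a default branch, with few deviations from it, is inspired by the algorithm of Fredman and Khachiyan for monotone dualization~\cite{FK96}. The bound on hitting sets in Lemma~\ref{lemma:sampling} is a standard one; see for instance~\cite{Lovasz75}.

\paragraph{Outline}
Section~\ref{sec:traces} restates completeness in terms of the faces of the list. Section~\ref{sec:criterion} presents the criterion and the idea of its proof. Section~\ref{sec:method} turns it into algorithms for certification and enumeration, and Section~\ref{sec:comparison} compares these with triangulation-based certificates. Complete proofs are in the appendices.

\section{Faces and Traces}\label{sec:traces}

Throughout the paper, $d\geq 1$, $n\geq 2$, and
\[
P=\{x\in\R^d : \scalar{a_i}{x}\leq b_i \text{ for all } i\in[n]\},\qquad [n]=\{1,\dots,n\}.
\]
The polyhedron $P$ is not assumed to be bounded, and the system may be redundant. We are given a set $V\subset P$ of $m\geq 2$ points, and we let
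\[
V_i=\{v\in V : \scalar{a_i}{v}=b_i\}\qquad (i\in[n]).
\]
The sets $V_i$ form the \emph{incidence matrix}. We say that $V$ is \emph{complete} if $P$ is a $d$-dimensional polytope and $V\supset\vertices(P)$. Equivalently, $P=\conv(V)$ and this set has dimension $d$. Lower-dimensional polytopes are handled by first restricting to their affine hull.

It is convenient to work with the faces of $\conv(V)$ rather than with those of $P$. A \emph{face} of $V$ is the set of points of $V$ lying in some face of $\conv(V)$. This includes $\varnothing$ and $V$. The dimension of a face is that of its affine hull, with $\dim\varnothing=-1$. The \emph{facets} and \emph{ridges} of a face $W$ are its faces of dimension $\dim W-1$ and $\dim W-2$. We use three classical facts~\cite[Proposition~2.3, Theorems~2.7 and~3.14]{Ziegler}.
\begin{enumerate}[label=F\arabic*., ref=F\arabic*]
\item\label{F1} Faces are closed under intersection, and the faces of a face $W$ are the faces of $V$ contained in $W$. A face contains all the points of $V$ in its affine hull, so the dimension increases strictly with inclusion.
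\item\label{F2} Every face $G\subsetneq W$ is the intersection of the facets of $W$ that contain it. A ridge of $W$ lies in exactly two facets of $W$.
\item\label{F3} Let $G\subsetneq W$ be faces. Any two facets of $W$ containing $G$ are joined by a sequence of facets containing $G$, in which consecutive members intersect in a ridge of $W$.
\end{enumerate}
Fact~\ref{F3} expresses the connectivity of the graph of the polytope whose face lattice is the opposite of the interval $[G,W]$.

Each $V_i$ is a face, since the $i$th inequality is valid on $V$. We call \emph{traces} the sets $V$ and $\varnothing$, together with all intersections of sets $V_i$. Traces are faces, and they are closed under intersection. They are the faces that the incidence matrix reveals. A trace is \emph{saturated} if all its faces are traces.

\begin{proposition}\label{prop:saturated}
Suppose that $\dim V=d$. Then $V$ is complete if and only if $V$ is saturated.
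\end{proposition}

The \emph{children} of a nonempty trace $W$ are the maximal traces strictly contained in $W$. There are at most $n$ of them (Lemma~\ref{lemma:children}). We list them by decreasing cardinality and break ties lexicographically; words such as ``first child'' refer to this order. The \emph{descendants} of $W$ \emph{at depth} $r$ are the traces obtained by passing $r$ times to a child, so $W$ is its own descendant at depth $0$.

The incidence matrix does not give the dimension of a trace, but it gives a lower bound. We define the \emph{height} by
\[
h(\varnothing)=-1,\qquad h(W)=1+h(\text{first child of }W).
\]
By~\ref{F1}, we have $h(W)\leq\dim W$. A trace is \emph{regular} if equality holds. In particular, if $h(V)=d$, then $V$ is regular and $\dim V=d$.

\section{Guided-Descent Criterion}\label{sec:criterion}

\subsection{Overview: Locating a Defect}

When $V$ is complete, the children of a trace are its facets, and each of its ridges lies in two of them. This suggests the following \emph{local test} at a trace $W$:
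\begin{enumerate}[label=L\arabic*., ref=L\arabic*]
\item\label{L1} every child $X$ of $W$ satisfies $h(X)=h(W)-1$;
\item\label{L2} for every child $X$ of $W$, each child of $X$ is contained in a child of $W$ other than $X$.
\end{enumerate}
The empty trace has no children and passes the test. If $h(V)=d$ and $V$ is incomplete, some trace fails the test (Lemma~\ref{lemma:short}). The difficulty is that failures may occur only far below $V$.

\begin{example}
Let $V=\{0,1\}^d$, and describe $P$ by the inequalities of the cube except $x_d\leq 1$. The traces are $\varnothing$ and the faces of the cube that are not contained in the top facet $x_d=1$. The only traces that fail the test are the edges parallel to the last axis, and they lie at depth $d-1$.
\end{example}

A failure can be reached from $V$ by always moving to the first unsaturated child. Of course, recognizing saturated children is the very problem we want to solve. We therefore replace this rule by one that can be computed. Given $S\subset V$, the \emph{descent guided by $S$} is the chain of traces that starts at $V$ and moves from $W$ to the first child $X$ such that
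\[
\#\big(S\cap(W\setminus X)\big)\leq 1 .
\]
It stops when there is no such child. Thus each step loses at most one point of $S$.

\subsection{The Statement}

\begin{theorem}\label{th:criterion}
Let $k\geq1$ be an integer, and let $s=2\lceil (d/k)\ln n\rceil$. The set $V$ is complete if and only if the following two conditions hold:
\begin{enumerate}[label=\arabic*., ref=\arabic*]
\item\label{cond:height} $h(V)=d$;
\item\label{cond:tests} for every $S\subset V$ with $\#S\leq s$ and every trace $W$ of the descent guided by $S$, all descendants of $W$ at depth less than $k$ pass the local test.
\end{enumerate}
\end{theorem}

We describe the idea of the proof, which is given in Appendix~\ref{app:criterion}. Suppose that $h(V)=d$ and that $V$ is incomplete. Let $V=W_d\supset W_{d-1}\supset\dots\supset W_e$ be the chain obtained by moving to the first unsaturated child until the local test fails. The last trace $W_e$ has a facet $Y_e$ that is not a trace. Going back up the chain, we extend it to facets $Y_j$ of $W_j$ that are not traces either. Each $Y_j$ has one more dimension than $Y_{j-1}$, so these facets have nested affine bases $B_e\subset\dots\subset B_d$. The correct child $W_{j-1}$ then misses exactly one point of $B_j$.

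Now consider a saturated child $X$ of $W_j$, which the descent must avoid. There are two cases.
\begin{itemize}
\item If $X$ misses at most $k$ points of $B_j$, then $X\cap Y_j$ is a trace of codimension at most $k+1$ in $W_j$, and it lies in the missing facet $Y_j$. This forces a failure fewer than $k$ steps below $W_j$, so there is no need to descend further.
\item If $X$ misses more than $k$ points of $B_j$, then a small random subset $S$ of $B_d$ is likely to contain two of them. The descent guided by $S$ then skips $X$.
\end{itemize}
The key point is that the bases are nested inside a single set of $d$ points. Hence one sample $S$ serves for all the levels at once.

\section{The Certification Method}\label{sec:method}

\subsection{Vertex-Set Completeness}

The method first evaluates the $n$ inequalities at the $m$ points. This verifies that $V\subset P$ and yields the incidence matrix. It then checks the two conditions of Theorem~\ref{th:criterion}. There are about $m^s$ guided descents, and each of their traces has about $n^{k-1}$ descendants to test. Taking $k=\lceil\sqrt{2d\ln m}\,\rceil$ balances the two factors.

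\begin{theorem}\label{th:completeness}
Given $d$ and the incidence matrix, one can decide whether $V$ is complete by computing $h(V)$ and running at most
\[
4(d+1)\,m^2\,n^{\sqrt{8d\ln m}}
\]
local tests. This takes deterministic time $O\big(d^2m^3n^{3+\sqrt{8d\ln m}}\big)$ and polynomial space.
\end{theorem}

The theorem applies in particular to the combinatorial completeness problem of~\cite{JZ04}. There, one is given a submatrix of the vertex-facet incidence matrix of some $d$-polytope, without coordinates, and one asks whether it is the whole matrix.

When few points lie on each hyperplane, the sample can be dispensed with. The first child is then the right one at all but a few steps.

\begin{theorem}\label{th:degeneracy}
Suppose that $\#V_i\leq d+\Delta$ for all $i\in[n]$, where $\Delta\geq0$. Given $d$ and the incidence matrix, one can decide whether $V$ is complete in deterministic time $m\,n^{O(1+\sqrt\Delta)}$.
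\end{theorem}

\begin{remark}\label{remark:polar}
As in~\cite{JZ04,AIS26}, polarity exchanges the roles of points and inequalities. Suppose that $h(V)=d$, and place the origin in the interior of $Q=\conv(V)$. Discard any inequality with $a_i=0$. Then all $b_i$ are positive, and we set $\bar a_i=a_i/b_i$. The points $\bar a_i$ lie in the polar $Q^\circ=\{z:\scalar{v}{z}\leq1\text{ for all }v\in V\}$, and their incidence matrix is the transpose of the original one. The polar of $P$ is the convex hull of $0$ and the $\bar a_i$, and $0$ is interior to $Q^\circ$. Hence $P=Q$ if and only if $Q^\circ=\conv\{\bar a_i\}_i$. The $\bar a_i$ may repeat, but the proofs hold verbatim for lists with repetitions, faces being sets of indices.

Theorems~\ref{th:completeness} and~\ref{th:degeneracy} therefore also hold with $m$ and $n$ exchanged. For example, if at most $d+\Delta$ inequalities are active at each point of $V$, completeness can be decided in time $n\,m^{O(1+\sqrt\Delta)}$. The case $\Delta=0$ covers simple polytopes given by their facets.
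\end{remark}

\subsection{Vertex Set and Vertex-Edge Graph}

The method of~\cite{AIS26} also certifies that the list is exact, and it certifies the graph of the polytope. Once completeness is known, traces and faces coincide, so both can be read off the incidence matrix.

\begin{corollary}\label{cor:graph}
Within the time bound of Theorem~\ref{th:completeness}, one can decide whether $P$ is a $d$-dimensional polytope with $\vertices(P)=V$, and if so compute its vertex-edge graph.
\end{corollary}

\subsection{Building a Complete List}

A failed test can be converted into a new vertex by linear programming. This gives an enumeration algorithm, along the lines of the reduction in~\cite{ABS97}.

\begin{theorem}\label{th:enumeration}
Let $P\subset\R^d$ be a polytope with $m\geq2$ vertices, given by $n$ rational inequalities of total encoding length $L$. The vertices of $P$ can be enumerated deterministically in time
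\[
n^{O(\sqrt{d\log m})}\,L^{O(1)}
\]
and in space polynomial in $L$ and $m$. The number $m$ need not be known in advance.
\end{theorem}

By the usual homogenization, the same bound holds for pointed polyhedra if $m$ counts both the vertices and the extreme rays. By polarity, it also holds for computing the $m$ facets of the convex hull of $n$ points.

\section{Comparison with Triangulation-Based Certificates}\label{sec:comparison}

We call \emph{covering family} of a $d$-dimensional polytope $P$ a collection $F$ of $d$-subsets of $[n]$ with two properties:
\begin{itemize}
\item for each $\sigma\in F$, the inequalities in $\sigma$ are all active at some point of $P$;
\item the cones $\cone\{a_i\}_{i\in\sigma}$, for $\sigma\in F$, cover $\R^d$.
\end{itemize}
The family $F$ in a valid certificate of~\cite[\S4.1]{AIS26} is a covering family. The first property is part of what their checker verifies, and the second is the conclusion of their odd-covering criterion. The authors note that $F$ is exponentially large for cross-polytopes, and they suggest passing to the polar in that case. We show that this remedy does not work in general.

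We use joins of polygons, a classical example of polytopes with few vertices and facets but many faces. Let $C_1,\dots,C_r\subset\R^3$ be cones over convex $q$-gons. Let $J_{r,q}$ be a section of $C_1\times\dots\times C_r$ by a hyperplane that avoids the origin and meets all the extreme rays, and describe it by its facet inequalities. It has dimension $d=3r-1$, and it has $n=rq$ facets and $m=rq$ vertices. Its polar is a section of the product of the dual cones, so it is of the same form.

\begin{proposition}\label{prop:lower}
Let $r\geq2$ and $q\geq4$. Every covering family of $J_{r,q}$, or of its polar, has at least $(q/2)^r$ members.
\end{proposition}

For $q=r$, we have $n=m=O(d^2)$, and the certificates of~\cite{AIS26} have size $n^{\Omega(d)}$. So does the face lattice, which has $(2q+2)^r$ elements. Theorem~\ref{th:completeness} gives the bound $n^{O(\sqrt{d\log d})}$. For $q=4$, we have $n=m=O(d)$, and the certificates have size $2^{\Omega(d)}$. Theorem~\ref{th:degeneracy} applies with $\Delta=r-1$ and gives $2^{O(\sqrt d\log d)}$.

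Joins are easy to treat by ad hoc means, so these examples only separate the general methods. Conversely, the method of~\cite{AIS26} is preferable whenever a small triangulation is available.

\section{Conclusion and Future Work}\label{sec:conclusion}

We have shown that the vertex set of an arbitrary polytope can be certified, and even computed, in a time whose exponent is $O(\sqrt{d\log m})$ instead of linear in $d$. This also constrains hardness proofs. Under the Exponential Time Hypothesis, no polynomial-time reduction can map 3-SAT formulas with $\ell$ variables to instances of the completeness problem, or of its complement, of dimension $O(\ell^{2-\varepsilon})$.

The result one would most like is a polynomial algorithm or, failing that, polynomial certificates. We have obtained neither, nor a quasi-polynomial bound. The square root comes from the trade-off between the depth $k$ and the sample size, which is of order $(d/k)\ln n$. This trade-off uses only a count of dimensions. It does not exploit the fact that a saturated trace is a polytope with few vertices and few facets at the same time, and we have not been able to turn that fact into a better bound. A polynomial algorithm may also fail to exist. The analogous problem of monotone dualization has a quasi-polynomial algorithm~\cite{FK96}, but no polynomial one under the Exponential Time Hypothesis~\cite{KKW26}. We know of no reduction from that problem to ours.

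On the formal side, the proof of Theorem~\ref{th:criterion} relies only on basic properties of faces and on a counting argument, and it involves no homology. It may therefore be a convenient target for a proof assistant.

\begin{thebibliography}{99}
\small
\bibitem{AIS26} X.~Allamigeon, Y.~Id-Sahra and P.-Y.~Strub. Formally certifying the vertex set of a polyhedron faster than informal enumeration. arXiv:2610.11913, 2026.
\bibitem{ABS97} D.~Avis, D.~Bremner and R.~Seidel. How good are convex hull algorithms? \emph{Comput. Geom.} 7:265--301, 1997.
\bibitem{AF92} D.~Avis and K.~Fukuda. A pivoting algorithm for convex hulls and vertex enumeration of arrangements and polyhedra. \emph{Discrete Comput. Geom.} 8:295--313, 1992.
\bibitem{Bremner99} D.~Bremner. Incremental convex hull algorithms are not output sensitive. \emph{Discrete Comput. Geom.} 21:57--68, 1999.
\bibitem{BFM98} D.~Bremner, K.~Fukuda and A.~Marzetta. Primal-dual methods for vertex and facet enumeration. \emph{Discrete Comput. Geom.} 20:333--357, 1998.
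\bibitem{BL98} M.~R.~Bussieck and M.~E.~L\"ubbecke. The vertex set of a 0/1-polytope is strongly P-enumerable. \emph{Comput. Geom.} 11:103--109, 1998.
\bibitem{Chazelle93} B.~Chazelle. An optimal convex hull algorithm in any fixed dimension. \emph{Discrete Comput. Geom.} 10:377--409, 1993.
\bibitem{Dobbins} M.~G.~Dobbins. Realizability of polytopes as a low rank matrix completion problem. arXiv:1012.3905, 2010.
\bibitem{FK96} M.~L.~Fredman and L.~Khachiyan. On the complexity of dualization of monotone disjunctive normal forms. \emph{J. Algorithms} 21:618--628, 1996.
\bibitem{FLM97} K.~Fukuda, T.~M.~Liebling and F.~Margot. Analysis of backtrack algorithms for listing all vertices and all faces of a convex polyhedron. \emph{Comput. Geom.} 8:1--12, 1997.
\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem{JZ04} M.~Joswig and G.~M.~Ziegler. Convex hulls, oracles, and homology. \emph{J. Symbolic Comput.} 38:1247--1259, 2004.
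\bibitem{KP02} V.~Kaibel and M.~E.~Pfetsch. Computing the face lattice of a polytope from its vertex-facet incidences. \emph{Comput. Geom.} 23:281--290, 2002.
\bibitem{KP03} V.~Kaibel and M.~E.~Pfetsch. Some algorithmic problems in polytope theory. In \emph{Algebra, Geometry, and Software Systems}, 23--47. Springer, 2003.
\bibitem{KBBEG08} L.~Khachiyan, E.~Boros, K.~Borys, K.~Elbassioni and V.~Gurvich. Generating all vertices of a polyhedron is hard. \emph{Discrete Comput. Geom.} 39:174--190, 2008.
\bibitem{KKW26} Y.~Kobayashi, K.~Kurita and K.~Wasa. An ETH-based quasipolynomial lower bound for Dualization. arXiv:2610.11473, 2026.
\bibitem{Lovasz75} L.~Lov\'asz. On the ratio of optimal integral and fractional covers. \emph{Discrete Math.} 13:383--390, 1975.
\bibitem{Schrijver} A.~Schrijver. \emph{Theory of Linear and Integer Programming}. Wiley, 1986.
\bibitem{Seymour94} P.~D.~Seymour. A note on hyperplane generation. \emph{J. Combin. Theory Ser. B} 61:88--91, 1994.
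\bibitem{Ziegler} G.~M.~Ziegler. \emph{Lectures on Polytopes}. Springer, 1995.
\end{thebibliography}

\appendix

\section{Properties of Traces}\label{app:traces}

We use the fact that every nonempty face of $P$ is obtained by turning some of the defining inequalities into equalities~\cite[\S8.3]{Schrijver}. Consequently, the intersection of $V$ with a face of $P$ is a trace.

\begin{proof}[Proof of Proposition~\ref{prop:saturated}]
If $V$ is complete, the faces of $\conv(V)$ are those of $P$, so all faces of $V$ are traces.

Conversely, suppose that $V$ is saturated, and let $Y$ be a facet of $V$. It is a trace distinct from $\varnothing$ and $V$, so $Y\subset V_i\neq V$ for some $i$. Since $\dim Y=d-1$, the $i$th inequality defines the corresponding facet of $\conv(V)$. A $d$-dimensional polytope is the intersection of the halfspaces defining its facets. Hence $P\subset\conv(V)\subset P$.
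\end{proof}

\begin{lemma}\label{lemma:children}
Let $W$ be a nonempty trace.
\begin{enumerate}[label=(\roman*), ref=(\roman*)]
\item\label{ch:form} Every nonempty child of $W$ has the form $W\cap V_i$. In particular, $W$ has at most $n$ children.
\item\label{ch:facet} A trace that is a facet of $W$ is a child of $W$.
\item\label{ch:regular} If $W$ is regular and satisfies~\ref{L1}, then its children are regular and are facets of $W$.
\item\label{ch:cost} The local test at $W$ can be run in time $O(dn^3m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{ch:form} A nonempty child $X$ differs from $V$, so it is an intersection of sets $V_i$. One of them does not contain $W$. For this one, $X\subset W\cap V_i\subsetneq W$, and maximality gives $X=W\cap V_i$. If $\varnothing$ is a child, then it is the only one.

\ref{ch:facet} By~\ref{F1}, no face lies strictly between $W$ and one of its facets.

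\ref{ch:regular} A child $X$ satisfies $\dim W-1=h(X)\leq\dim X\leq\dim W-1$.

\ref{ch:cost} By~\ref{ch:form}, the ordered list of children of a trace can be computed in time $O(n^2m)$. A height requires at most $d+1$ such lists. Condition~\ref{L1} requires at most $n+1$ heights. Condition~\ref{L2} requires at most $n+1$ lists and $n^3$ inclusion tests.
\end{proof}

\section{Guided-Descent Criterion: Extra Statements and Proofs}\label{app:criterion}

Given traces $G\subset W$, we say that $W$ is \emph{saturated above $G$} if every face $Y$ with $G\subset Y\subset W$ is a trace. Thus ``saturated'' means ``saturated above $\varnothing$''. If $W$ is not saturated above $G$, some face lies strictly between the two, so
\begin{equation}\label{eq:gap}
\dim W\geq\dim G+2 .
\end{equation}

\begin{lemma}\label{lemma:propagation}
Let $G\subset W$ be traces. Suppose that $W$ is regular, passes the local test, and is not saturated above $G$. Then some child $X\supset G$ of $W$ is not saturated above $G$.
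\end{lemma}

\begin{proof}
Let $\mathcal X$ be the set of children of $W$ that contain $G$. It is nonempty, because $G$ is a trace strictly contained in $W$. By Lemma~\ref{lemma:children}\ref{ch:regular}, all children of $W$ are facets of $W$. Suppose for a contradiction that every member of $\mathcal X$ is saturated above $G$.

Let $X\in\mathcal X$, and let $X'\supset G$ be a facet of $W$ such that $Z=X\cap X'$ is a ridge of $W$. Since $G\subset Z\subset X$, the face $Z$ is a trace. It is a facet of $X$, hence a child of $X$ by Lemma~\ref{lemma:children}\ref{ch:facet}. By~\ref{L2}, it lies in a child of $W$ other than $X$. That child is a facet of $W$, so it equals $X'$ by~\ref{F2}. Thus $X'\in\mathcal X$.

By~\ref{F3}, every facet of $W$ containing $G$ belongs to $\mathcal X$. By~\ref{F2}, every face $Y$ with $G\subset Y\subsetneq W$ is an intersection of such facets, and is therefore a trace. So $W$ is saturated above $G$, a contradiction.
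\end{proof}

\begin{lemma}\label{lemma:short}
Let $G\subset W$ be traces. If $W$ is regular and not saturated above $G$, then some descendant of $W$ at depth at most $\dim W-\dim G-2$ fails the local test.
\end{lemma}

\begin{proof}
As long as the current trace passes the test, move to a child given by Lemma~\ref{lemma:propagation}. By Lemma~\ref{lemma:children}\ref{ch:regular}, this child is regular and has one dimension less. It is not saturated above $G$, so its dimension is at least $\dim G+2$ by~\eqref{eq:gap}. The process thus stops within the stated number of steps.
\end{proof}

\begin{lemma}\label{lemma:chain}
Suppose that $h(V)=d$ and that $V$ is not saturated. Then there exist an integer $e\in[d]$, regular traces $V=W_d\supset W_{d-1}\supset\dots\supset W_e$ with $\dim W_j=j$, and a set $B\subset V$ of $d$ points, with the following properties, where $B_j=B\cap W_j$.
\begin{enumerate}[label=(\alph*), ref=(\alph*)]
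\item\label{chain:a} The trace $W_e$ fails the local test. For $j>e$, the trace $W_j$ passes it, and $W_{j-1}$ is its first unsaturated child.
\item\label{chain:b} For $j>e$, the set $B_j\setminus W_{j-1}$ consists of one point.
\item\label{chain:c} Let $k\geq1$ and $e\leq j\leq d$. If $W_j$ has a saturated child $X$ with $\#(B_j\setminus X)\leq k$, then some descendant of $W_j$ at depth less than $k$ fails the local test.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The chain.} The trace $W_d=V$ is regular, unsaturated and of dimension $d$. Suppose that $W_j$ is regular, unsaturated and of dimension $j$, and that it passes the test. By Lemma~\ref{lemma:propagation} with $G=\varnothing$, it has an unsaturated child. Let $W_{j-1}$ be the first one. It is regular and of dimension $j-1$ by Lemma~\ref{lemma:children}\ref{ch:regular}. Unsaturated traces have dimension at least $1$ by~\eqref{eq:gap}. Hence the construction ends at some $W_e$ with $e\geq1$, which fails the test. This proves~\ref{chain:a}.

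\emph{The missing facets.} Since $W_e$ is unsaturated, \ref{F2} shows that it has a facet $Y_e$ that is not a trace. Let $j>e$, and suppose that $Y_{j-1}$ is a facet of $W_{j-1}$ that is not a trace. Then $Y_{j-1}$ is a ridge of $W_j$. Let $Y_j$ be the facet of $W_j$, other than $W_{j-1}$, that contains it. By~\ref{F2},
\begin{equation}\label{eq:nested}
Y_j\cap W_{j-1}=Y_{j-1}.
\end{equation}
As $W_{j-1}$ is a trace and $Y_{j-1}$ is not, $Y_j$ is not a trace.

\emph{The basis.} Choose affinely independent points $u_1,\dots,u_e$ in $Y_e$, which has dimension $e-1$. For $j>e$, choose $u_j\in Y_j\setminus Y_{j-1}$. Let $B=\{u_1,\dots,u_d\}$. For $j>e$, the point $u_j$ lies outside the affine hull of $Y_{j-1}$ by~\ref{F1}, so $B$ is affinely independent. Moreover, $u_j\notin W_{j-1}$ by~\eqref{eq:nested}. It follows that
\[
B_j=\{u_1,\dots,u_j\}\subset Y_j\qquad(e\leq j\leq d),
\]
and that $B_j\setminus W_{j-1}=\{u_j\}$ for $j>e$. This proves~\ref{chain:b}.

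Finally, let $X$ be as in~\ref{chain:c}, and set $G=X\cap Y_j$. This is a face of the saturated trace $X$, hence a trace. It contains the affinely independent set $B_j\cap X$, which has at least $j-k$ points. So $\dim G\geq j-k-1$. The face $Y_j$ shows that $W_j$ is not saturated above $G$. By Lemma~\ref{lemma:short}, the test fails at a descendant of $W_j$ at depth at most $j-(j-k-1)-2=k-1$.
\end{proof}

\begin{lemma}\label{lemma:sampling}
Let $B$ be a set of $d$ elements, and let $k\geq1$ be an integer. Consider at most $n$ subsets of $B$, each with more than $k$ elements. Then there is a set $S\subset B$ with $\#S\leq2\lceil(d/k)\ln n\rceil$ that meets each of them in at least two elements.
\end{lemma}

\begin{proof}
If there is no subset, take $S=\varnothing$. Otherwise $k<d$. Let $t=\lceil(d/k)\ln n\rceil$, and draw $t$ elements of $B$ independently and uniformly. A given set with at least $k$ elements is missed with probability at most $(1-k/d)^t<e^{-kt/d}\leq1/n$. By the union bound, any family of at most $n$ such sets can be hit with at most $t$ elements.

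Apply this to the given subsets to obtain a set $S_1$. Remove one element of $S_1$ from each subset. At least $k$ elements remain in each, so a second application gives a set $S_2$ that hits all the remainders. Take $S=S_1\cup S_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:criterion}]
Suppose that $V$ is complete. By Proposition~\ref{prop:saturated}, all faces are traces. The children of a trace are then its facets, and its height is its dimension. Thus $h(V)=d$, and every trace satisfies~\ref{L1}. Every trace also satisfies~\ref{L2}, by~\ref{F2}.

Conversely, suppose that $h(V)=d$ and that $V$ is not complete. We show that Condition~\ref{cond:tests} is violated. By Proposition~\ref{prop:saturated}, $V$ is not saturated, so Lemma~\ref{lemma:chain} applies. Let $f$ be the largest $j\in\{e,\dots,d\}$ such that either $j=e$, or $W_j$ has a saturated child $X$ with $\#(B_j\setminus X)\leq k$. By parts~\ref{chain:a} and~\ref{chain:c} of the lemma, some descendant of $W_f$ at depth less than $k$ fails the local test. It remains to find a set $S$ with $\#S\leq s$ whose guided descent contains $W_f$.

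For $i\in[n]$, let $\Lambda_i$ be the set of indices $j>f$ such that $W_j\cap V_i$ is a saturated child of $W_j$. When $\Lambda_i\neq\varnothing$, set
\[
E_i=B_{\min\Lambda_i}\setminus V_i .
\]
By the maximality of $f$, we have $\#E_i>k$. Since the sets $B_j$ increase with $j$,
\begin{equation}\label{eq:Ei}
E_i\subset W_j\setminus V_i\qquad\text{for all }j\in\Lambda_i .
\end{equation}
Lemma~\ref{lemma:sampling} provides $S\subset B$ with $\#S\leq s$ that meets every $E_i$ in at least two points.

The descent guided by $S$ starts at $W_d$. Suppose that it has reached $W_j$ with $j>f$, and let $X$ be a child of $W_j$ that precedes $W_{j-1}$. By~\ref{chain:a}, $X$ is saturated. By Lemma~\ref{lemma:children}\ref{ch:regular}, it has dimension $j-1\geq1$, so it is nonempty. Hence $X=W_j\cap V_i$ for some $i$, and $j\in\Lambda_i$. By~\eqref{eq:Ei}, the set $W_j\setminus X$ contains at least two points of $S$, so the descent skips $X$. On the other hand,
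\[
S\cap(W_j\setminus W_{j-1})\subset B_j\setminus W_{j-1},
\]
and the right-hand side is a single point by~\ref{chain:b}. So the descent moves to $W_{j-1}$. By induction, it reaches $W_f$.
\end{proof}

\section{Certification Method: Extra Statements and Proofs}\label{app:method}

\begin{proof}[Proof of Theorem~\ref{th:completeness}]
Let $\kappa=\sqrt{2d\ln m}$, and apply Theorem~\ref{th:criterion} with $k=\lceil\kappa\rceil$. Then $s\leq2+(2d/k)\ln n$, so
\[
m^s\leq m^2\,n^{(2d\ln m)/k}=m^2\,n^{\kappa^2/k}\leq m^2n^\kappa .
\]
There are at most $m^s+1\leq2m^s$ subsets of $V$ with at most $s$ points. Each guided descent contains at most $d+1$ nonempty traces. Each of these has at most $1+n+\dots+n^{k-1}\leq2n^{k-1}\leq2n^\kappa$ descendants at depth less than $k$, counted with multiplicity. The number of local tests is therefore at most $4(d+1)m^2n^{2\kappa}$, and $2\kappa=\sqrt{8d\ln m}$.

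The time bound follows from Lemma~\ref{lemma:children}\ref{ch:cost}, since generating the traces costs less than testing them. The subsets can be generated one at a time and the descendants explored depth first, so polynomial space suffices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:degeneracy}]
We reject if $h(V)\neq d$. Otherwise $d\leq n$, because the chain defining $h(V)$ contains $d$ nonempty children, and by Lemma~\ref{lemma:children}\ref{ch:form} each of them uses a new inequality.

Let $k=\lfloor\sqrt\Delta\rfloor+1$. Call a step from a trace to one of its children a \emph{deviation} if that child is not the first one. Consider all traces that can be reached from $V$ with at most $1+\Delta/k$ deviations. We run the local test at all their descendants at depth less than $k$, and we accept if every test is passed. A path from $V$ has at most $d+1$ steps, and it is determined by its length together with the position and target of each deviation. So there are $n^{O(1+\Delta/k+k)}=n^{O(1+\sqrt\Delta)}$ tests, which gives the time bound.

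If $V$ is complete, all traces pass the test, as in the proof of Theorem~\ref{th:criterion}. Otherwise, take the chain of Lemma~\ref{lemma:chain}. Let $f$ be the largest $j\in\{e,\dots,d\}$ such that either $j=e$, or $W_j$ has a saturated child $X$ with $\#(W_j\setminus X)\leq k$. Since $B_j\subset W_j$, parts~\ref{chain:a} and~\ref{chain:c} show that a descendant of $W_f$ at depth less than $k$ fails the test. It remains to count the deviations on the path from $W_d$ to $W_f$. We may assume that $f<d$.

Define $\ex(W)=\#W-\dim W-1$, which is nonnegative. For $j>f$,
\[
\ex(W_j)-\ex(W_{j-1})=\#(W_j\setminus W_{j-1})-1\geq0 .
\]
Moreover, $W_{d-1}$ is one of the sets $V_i$, so $\ex(W_{d-1})\leq\Delta$. Suppose that the step from $W_j$ to $W_{j-1}$ is a deviation. Then the first child $X$ of $W_j$ is saturated, so $\#(W_j\setminus X)>k$ by the maximality of $f$. Children are listed by decreasing cardinality, hence $\#(W_j\setminus W_{j-1})>k$ as well. The quantity $\ex$ thus drops by at least $k$ at this step. There are therefore at most $\Delta/k$ deviations after the first step.
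\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:graph}]
First decide whether $V$ is complete. If it is, the traces are the faces of $P$ intersected with $V$, and heights are dimensions. The smallest trace containing a nonempty set is the intersection of the $V_i$ that contain it, or $V$ if there are none. A point $v$ is a vertex if and only if the smallest trace containing it is $\{v\}$. Two vertices are adjacent if and only if the smallest trace containing both has height $1$. These checks take time $O(dn^2m^3)$ in total.
\end{proof}

For the enumeration algorithm, we use two standard facts about rational polytopes given by inequalities~\cite[\S6.5]{GLS}. An optimal vertex for a linear objective can be computed in polynomial time. So can the affine hull, together with a maximal affinely independent set of vertices.

\begin{lemma}\label{lemma:facet}
Suppose that $V$ is rational. Given faces $G\subsetneq U$ of $V$ with $\dim U\geq1$, and a point $v\in U\setminus G$, one can compute in polynomial time a facet of $U$ that contains $G$ and not $v$, together with an inequality defining it.
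\end{lemma}

\begin{proof}
Place the origin at the barycenter of $U$, and work in the linear span of $U$. The vertices of the polytope $\{z:\scalar{u}{z}\leq1\text{ for all }u\in U\}$ correspond to the facets of $U$. Those satisfying $\scalar{u}{z}=1$ for all $u\in G$ correspond to the facets containing $G$. Minimize $\scalar{v}{z}$ subject to these equalities. By~\ref{F2}, the minimum is less than $1$, so an optimal vertex gives the required facet.
\end{proof}

\begin{lemma}\label{lemma:new-vertex}
Suppose that $P$ is a rational polytope, that $V$ is rational, and that $\dim V=d$. If $h(V)\neq d$, or if a trace $W$ failing the local test is given, then one can compute in polynomial time a vertex of $P$ outside $\conv(V)$.
\end{lemma}

\begin{proof}
We first find a face $Y$ that is not a trace. Consider the pairs $(U,X)$, formed by a trace and one of its children, that are examined while computing $h(V)$ and, if $W$ is given, while running the test at $W$. This includes the pairs met in the height computations. There are polynomially many such pairs, and we compute the dimensions of their members.

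Suppose that some pair satisfies $\dim X<\dim U-1$. Use Lemma~\ref{lemma:facet} to find a facet $Y$ of $U$ containing $X$. Since $X$ is a child of $U$ and $X\subsetneq Y\subsetneq U$, the face $Y$ is not a trace.

Otherwise, every computed height equals the corresponding dimension. So $h(V)=d$, and $W$ satisfies~\ref{L1} and violates~\ref{L2}. We obtain a child $X$ of $W$ and a ridge $Z\subset X$ of $W$ that lies in no other child. Apply Lemma~\ref{lemma:facet} to $Z\subsetneq W$ with a point of $X\setminus Z$. This gives the second facet $Y$ of $W$ containing $Z$. It is not a child of $W$, hence not a trace by Lemma~\ref{lemma:children}\ref{ch:facet}.

Next, for each $v\in V\setminus Y$, compute a facet of $V$ that contains $Y$ and not $v$. The intersection of these facets is $Y$, so one of them, say $Y'$, is not a trace. We can recognize it by comparing each facet with the smallest trace containing it. Let $\scalar{c}{x}\leq\beta$ be the inequality defining $Y'$. If it were valid on $P$, then $Y'$ would be the intersection of $V$ with a face of $P$, and hence a trace. Therefore any vertex of $P$ maximizing $\scalar{c}{x}$ violates this inequality, and lies outside $\conv(V)$.
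\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:enumeration}]
After restricting to the affine hull of $P$, we may assume that $\dim P=d$. Initialize $V$ with $d+1$ affinely independent vertices. Run the algorithm of Theorem~\ref{th:completeness} on the current set $V$. If it accepts, stop. Otherwise, add the vertex given by Lemma~\ref{lemma:new-vertex} and repeat.

There are at most $m$ rounds, $\#V\leq m$ throughout, and each vertex has encoding length polynomial in $L$. The total time is therefore $m^{O(1)}n^{O(\sqrt{d\log m})}L^{O(1)}$, and the space is polynomial in $L$ and $m$. Finally, $m\leq\binom nd\leq n^d$, so
\[
\log_n m\leq\sqrt{d\log_n m}\leq\sqrt{d\log_2m}.
\]
The factor $m^{O(1)}$ is thus absorbed in $n^{O(\sqrt{d\log m})}$.
\end{proof}

\section{Lower Bound on Covering Families}\label{app:lower}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
The polar of $J_{r,q}$ is of the same form, so it suffices to treat $P=J_{r,q}$. Each facet of $P$ corresponds to an edge of one of the $r$ polygons. It contains the two endpoints of that edge and all the vertices of the other polygons. The normal vectors $a_i$ associated with the $t$th polygon are restrictions of linear forms on the $t$th factor $\R^3$. They therefore span a space of dimension at most $3$.

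Let $F$ be a covering family. Let $F'$ consist of those $\sigma\in F$ for which the vectors $a_i$, $i\in\sigma$, are linearly independent. The other cones have dimension less than $d$, so the cones of $F'$ cover a dense subset of $\R^d$. Being closed and finitely many, they cover $\R^d$.

Choose one vertex $v_t$ in each polygon. Let $\tau$ be the set of the $2r$ inequalities associated with the edges incident to the chosen vertices. These inequalities are simultaneously active exactly on the face $\Phi=\conv\{v_1,\dots,v_r\}$, and no other inequality is active on the whole of $\Phi$. As $\dim\Phi=r-1=d-2r$, the vectors $a_i$, $i\in\tau$, are linearly independent. Set $c=\sum_{i\in\tau}a_i$. The maximizers of $\scalar{c}{\cdot}$ over $P$ form the face $\Phi$.

There exists $\sigma\in F'$ such that $c=\sum_{i\in\sigma}\lambda_ia_i$ with all $\lambda_i\geq0$. The inequalities in $\sigma$ are all active at some point of $P$, so the maximum of $\scalar{c}{\cdot}$ over $P$ equals $\sum_{i\in\sigma}\lambda_ib_i$. Consequently,
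\[
\sum_{i\in\sigma}\lambda_i\big(b_i-\scalar{a_i}{y}\big)=0\qquad\text{for all }y\in\Phi .
\]
Every term is nonnegative, so $\lambda_i>0$ implies $i\in\tau$. By linear independence, the two expressions of $c$ coincide, and hence $\tau\subset\sigma$.

We have shown that each of the $q^r$ possible sets $\tau$ is contained in a member of $F'$. A member of $F'$ contains at most three edges of each polygon. Since $q\geq4$, three edges include at most two pairs of consecutive edges. So a member of $F'$ contains at most $2^r$ of the sets $\tau$, and $\#F\geq\#F'\geq(q/2)^r$.
\end{proof}

\end{document}
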